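\documentclass[12pt,onecolumn]{IEEEtran}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,cite}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newtheorem{corollary}{Corollary}
\newtheorem{definition}{Definition}
\newtheorem{remark}{Remark}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Cs}{\mathcal C}
\newcommand{\Ss}{\mathcal S}
\newcommand{\Pp}{\mathcal P}
\newcommand{\Qp}{\mathcal Q}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\lcm}{lcm}

\begin{document}
\title{Block-Toeplitz and Block-Circulant Hadamard Matrices of Order $2^tm$ with Bounded $t$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Du and Jiang constructed block-circulant Hadamard matrices of order $2^tm$ with $t\approx0.15\log_2m$ and block size about $m^{0.15}$. We show that $t$ can be kept constant while the block size grows more slowly than any prescribed iterated logarithm. Let $L_j$ be the $j$-fold logarithm. For each $j$ there is a constant $t$ such that, for every $m$, some Hadamard matrix of order $2^tm$ is block-Toeplitz with block size $O(L_j(m))$, apart from a border of width $O(L_j(m))$. For almost all $m$ the matrix can be taken block-circulant, with no border. Consequently, every dimension $N$ divisible by a fixed power of two has a Hadamard transform computable in $O(N\log N)$ operations.
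\end{abstract}

\section{Introduction}
In a Golay complementary sequence (GCS) set, the aperiodic autocorrelations of the sequences cancel at every nonzero shift \cite{golay,tseng}. A complete complementary code consists of $g$ such sets of cardinality $g$ whose cross-correlations also cancel \cite{suehiro}. A binary code of this kind with length $n$ gives a block-circulant Hadamard matrix of order $gn$ with block size $g$. When $g$ is small, a few sequences describe the whole matrix, and it can be applied to a vector by the fast Fourier transform (FFT).

Two questions therefore arise for Hadamard matrices of order $2^tm$: how small can the exponent $t$ be, and how much shift structure can be retained? The Hadamard conjecture predicts that $t=2$ suffices for existence. Seberry \cite{seberry} obtained $t\approx2\log_2m$, and the coefficient was lowered by Craigen \cite{craigen}, by Craigen, Holzmann and Kharaghani \cite{chk}, and by Livinskyi \cite{livinskyi}. Du and Jiang \cite[Theorem 3]{dujiang} reached $t=6\lfloor\frac1{40}\log_2m\rfloor+10$ with block-circulant matrices of block size $2^{t-2}$. A recent preprint of Kolpakov \cite{kolpakov} gives $t=O(3^{\log^*m})$, where $\log^*m$ counts the logarithms needed to bring $m$ down to $2$. Verma \cite{verma} obtained skew matrices with $t=O(\log m)$. All these exponents are unbounded, and \cite[Problem 13]{survey} asks whether a constant suffices, with no structure required.

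In this paper we control the exponent and the shift structure together. We prove two results, for an arbitrary fixed $j$ and with $t$ depending only on $j$. First, for \emph{every} $m$ there is a Hadamard matrix of order $2^tm$ that is block-Toeplitz apart from a border, where both the block size and the border are bounded by a constant times the $j$-fold logarithm of $m$ (Theorem \ref{thm:main}). Second, for almost all $m$ there is a block-circulant one, as in \cite{dujiang}, with the same bound on the block size (Theorem \ref{thm:circ}).

The proof begins with complete complementary codes of arbitrary even length whose size is very small and contains only a bounded power of two. The odd part of the size would normally divide the order of the Hadamard matrix. We remove it by joining circulant pieces built on different primes, and the joints disturb very few rows and columns. The constants are large, so we obtain nothing new at small orders.

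Notations: logarithms are to the base $2$, $L_0(x)=x$ and $L_{j+1}(x)=\log(2+L_j(x))$. Intervals consist of integers. $I$ and $J$ are the identity and all-one matrices, and $\otimes$ is the Kronecker product. A \emph{sign matrix} has entries $\pm1$. A \emph{weighing matrix} of weight $\nu$ is a square $\{0,\pm1\}$-matrix $W$ with $WW^T=\nu I$. The \emph{pattern} of a matrix is its entrywise absolute value. For a matrix of Laurent polynomials, $U^*(z)=U(z^{-1})^T$, and likewise in several variables. A matrix is \emph{block-Toeplitz} with block size $K$ if it is an array of $K\times K$ blocks whose $(x,y)$ block depends only on $y-x$. It is \emph{block-circulant} if this difference may be taken cyclically. Implied constants may depend on $j$ and on the fixed primes involved.

\section{Preliminaries}
Section \ref{sec:codes} introduces the two kinds of matrix polynomials that we use, and Section \ref{sec:known} lists the results that we quote.

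\subsection{Complete Complementary Codes and Selectors}\label{sec:codes}
\begin{definition}
Let $U(z)=\sum_{i=0}^{n-1}U_iz^i$ with $g\times g$ coefficients. We call $U$ a \emph{code} of size $g$ and length $n$ if each $U_i$ is a sign matrix and $UU^*=gnI$. We call it a \emph{selector} if each row of each $U_i$ has exactly one nonzero entry, equal to $\pm1$, and $UU^*=nI$. The sets of lengths of codes and of selectors of size $g$ are denoted by $\Cs(g)$ and $\Ss(g)$. Both contain $0$, by the zero matrix.
\end{definition}

Each row of a code is a binary GCS set. Replacing $z$ by the cyclic shift of order $n$ turns a code into a block-circulant Hadamard matrix with block size $g$. The following operations are of the kind used by Kolpakov \cite{kolpakov}.

\begin{lemma}\label{lem:basic}
\begin{enumerate}
\item[(a)] $\Ss(g)\cdot\Ss(g)\subseteq\Ss(g)$ and $\Ss(g)\cdot\Cs(g)\subseteq\Cs(g)$.
\item[(b)] If $n\in\Cs(g)$, then $gn\in\Ss(g)$.
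\item[(c)] $\Ss(g)\subseteq\Ss(kg)$ for $k\ge1$. Moreover, $\Ss(g)\cap\Ss(g')\subseteq\Ss(h)$ whenever $\gcd(g,g')\mid h$ and $h\ge\lcm(g,g')$.
\item[(d)] If $h$ is a Hadamard order, then $1\in\Cs(h)$, $h\in\Ss(h)$, $\Ss(h)\subseteq\Cs(h)$ and $\Cs(g)\subseteq\Cs(hg)$.
\end{enumerate}
\end{lemma}
\begin{proof}
For (a), take $X(z)U(z^n)$, where $X$ is a selector of length $n$. Its coefficients are the matrices $X_iU_k$, whose rows are rows of $U_k$ up to sign. For (b), take $U(z^g)\diag(1,z,\dots,z^{g-1})$. For (c), take direct sums, since $h$ is a nonnegative integer combination of $g$ and $g'$. Part (d) follows from (a), (b) and the Kronecker product.
\end{proof}

\begin{definition}
Square matrices $T_1,\dots,T_r$ of Laurent polynomials form a \emph{commuting family} if $T_iT_k=T_kT_i$ and $T_iT_k^*=T_k^*T_i$ for all $i,k$.
\end{definition}

\subsection{Known Results}\label{sec:known}
\begin{proposition}[\cite{mx}]\label{prop:mx}
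For every odd $x$ there is a Hadamard matrix of order $4x^4$.
\end{proposition}
In particular, if $g$ is an even fourth power, then $g$ and $g/2$ are Hadamard orders.

\begin{proposition}[Drappeau and Shao \cite{ds}]\label{prop:ds}
There are absolute constants $s$ and $\gamma\ge1$ such that every sufficiently large integer $n$ is a sum of $s$ fourth powers of integers having no prime factor above $(\log n)^\gamma$.
\end{proposition}
We enlarge $s$ so that the remaining $n$ are sums of at most $s$ ones, and keep $s$ and $\gamma$ fixed from now on. A positive integer $x$ with no prime factor above $y$ is a product of at most
\begin{equation}\label{eq:factors}
1+2\log x/\log y
\end{equation}
integers in $[1,y]$, as one sees by merging two factors whenever both are at most $\sqrt y$.

Golay pairs exist in all lengths $2^i$ \cite{golay}. Let $n$ be even, with $e$ ones in its binary expansion. Split an interval of length $n$ according to this expansion, and put a Golay pair on the two halves of each part. This gives $2e$ polynomials $f$ with coefficients $\pm1$, whose supports partition the interval, such that
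\begin{equation}\label{eq:golay}
\textstyle\sum_f ff^*=n.
\end{equation}
We call them the \emph{Golay polynomials} of the interval.

Finally, for a prime power $b\equiv1\pmod4$, the Paley matrix $Q$ of order $b$ \cite{paley} is symmetric, has pattern $J-I$, and satisfies $Q^2=bI-J$ and $QJ=JQ=0$.

\section{Construction of Codes of Arbitrary Even Length}
In this section we construct long codes of very small size. What matters later is that the power of two in the size does not grow with the length.

\begin{theorem}\label{thm:codes}
For every $j\ge1$ there is a power $c\ge16$ of $16$ with the following property. If $p$ is an odd prime, $N$ is sufficiently large in terms of $j$ and $p$, and $\beta\ge L_j(N)$ is an integer, then $\Cs(cp^{4\beta})$ contains all even numbers in $[0,N]$.
\end{theorem}

Lemma \ref{lem:basic} multiplies lengths. To prove Theorem \ref{thm:codes} we also need to add them.

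\subsection{Adding the Lengths of Codes}
We use the Jordan--Wigner matrices. Nilpotent anticommuting blocks play the same role in \cite{verma}, and the underlying idea is that of signed groups \cite{craigen}. Let
\[
P=\begin{bmatrix}0&1\\1&0\end{bmatrix},\quad
F=\begin{bmatrix}1&-1\\1&-1\end{bmatrix},\quad
F_i=P^{\otimes(i-1)}\otimes F\otimes I_2^{\otimes(r-i)}\quad(1\le i\le r).
\]
Index their rows and columns by $\{0,1\}^r$, and call an index even or odd according to its sum. Every row of $F_i$ or $F_i^T$ has exactly two nonzero entries, one in an even column and one in an odd column. Let $R$ be the direct sum of two Hadamard matrices of order $2^{r-1}$, one on the even indices and one on the odd indices. Then $RR^T=2^{r-1}I$, and all $F_iR$ and $F_i^TR$ are sign matrices.

\begin{lemma}\label{lem:jw}
Let $T_1,\dots,T_r$ be a commuting family with $\sum_iT_iT_i^*=\nu I$, and put
\begin{equation}\label{eq:S}
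S=\sum_{i=1}^r\left(T_i\otimes F_i+z^{-1}T_i^*\otimes F_i^T\right),\qquad \widetilde S=S(I\otimes R).
\end{equation}
Then $SS^*=4\nu I$ and $\widetilde S\widetilde S^*=2^{r+1}\nu I$.
\end{lemma}
\begin{proof}
We have $F^2=0$, $FF^T+F^TF=4I$ and $PF=-FP$. Hence $F_iF_k+F_kF_i=0$ and $F_iF_k^T+F_k^TF_i=4\delta_{ik}I$. Thus $A=\sum_iT_i\otimes F_i$ satisfies $A^2=0$ and $AA^*+A^*A=4\nu I$. Since $S=A+z^{-1}A^*$, both identities follow.
\end{proof}

Different codes need not commute. The next lemma makes them commute by means of rank-one blocks taken from a Hadamard matrix, a device going back to Kharaghani \cite{kharaghani}.

\begin{lemma}\label{lem:commute}
Let the Hadamard order $g$ be a square, and let $r\ge1$. For a $g\times g$ matrix $A$, write $A_{(i)}=I_g^{\otimes(i-1)}\otimes A\otimes I_g^{\otimes(r-i)}$. There are a permutation matrix $V$ of order $g^{r-1}$ and a matrix $\Lambda$ of order $g^{2r-1}$ with $\Lambda^T\Lambda=g^{r-1}I$, such that
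\begin{equation}\label{eq:phi}
\phi_i(A)=\Lambda(A_{(i)}\otimes V)\Lambda^T\qquad(1\le i\le r)
\end{equation}
is a sign matrix whenever $A$ is one.
\end{lemma}
\begin{proof}
Index $A$ by the group $\Gamma=(\Z/\sqrt g\,\Z)^2$. Let $\omega(x,y)=(y,x+y)$. Both $\omega$ and $\omega-1$ are automorphisms of $\Gamma$, and we let them act coordinatewise on $\Gamma^r$. Let $\Gamma_0\subseteq\Gamma^r$ consist of the vectors with sum zero, and let $u_\alpha$, $\alpha\in\Gamma_0$, be the columns of a Hadamard matrix of order $g^{r-1}$. With $e$ denoting standard basis vectors, define
\[
\Lambda(e_x\otimes e_\alpha)=e_{x+\alpha}\otimes u_\alpha\quad(x\in\Gamma^r,\ \alpha\in\Gamma_0),\qquad V=\sum_\alpha e_\alpha e_{\omega\alpha}^T.
\]
The $(x,y)$ block of $\phi_i(A)$ is $\sum_\alpha A_{(i)}(x-\alpha,y-\omega\alpha)\,u_\alpha u_{\omega\alpha}^T$. A term is nonzero exactly when $(\omega-1)\alpha_k=y_k-x_k$ for all $k\ne i$. Precisely one $\alpha\in\Gamma_0$ satisfies these equations, so the block is $\pm u_\alpha u_{\omega\alpha}^T$.
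\end{proof}

Apply $\phi_i$ to polynomials coefficientwise. By \eqref{eq:phi}, if $U_iU_i^*=gn_iI$ for each $i$, then the $\phi_i(U_i)$ form a commuting family and $\phi_i(U_i)\phi_i(U_i)^*=g^{2r-1}n_iI$.

\begin{corollary}\label{cor:sum}
If $g$ is an even fourth power and $n_1,\dots,n_r\in\Cs(g)$, then $2(n_1+\dots+n_r)\in\Cs(g^{3r})$.
\end{corollary}
\begin{proof}
Let $U_i$ be a code of length $n_i$, and let $n=\sum n_i$. Apply Lemma \ref{lem:jw} to $T_i=z^{n_1+\dots+n_{i-1}}\phi_i(U_i)$. Each exponent in $[-n,n)$ occurs in exactly one of the $2r$ terms of \eqref{eq:S}. So $z^n\widetilde S$ is a code of length $2n$ and size $2^rg^{2r-1}$. Multiply the size by the Hadamard order $g(g/2)^r$.
\end{proof}

The following variant will be used in Section \ref{sec:two}.

\begin{corollary}\label{cor:blocks}
Let $g=cx$, where $c\ge16$ is a power of $16$ and $x$ is an odd fourth power, and put $\kappa=c^{15}$. Let $U_1,U_2,U_3$ be $g\times g$ matrix polynomials, in one or more variables, whose nonzero coefficients are sign matrices and which satisfy $U_iU_i^*=gn_iI$. Then there are a Hadamard matrix $M$ of order $\kappa$ and matrix polynomials $Y_i$ of order $x^5\kappa$, with sign matrices as coefficients at the same monomials as $U_i$, such that $Y_iY_i^*=x^5\kappa n_iI$ and $Y_1,Y_2,Y_3,I_{x^5}\otimes M$ form a commuting family.
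\end{corollary}
\begin{proof}
Lemma \ref{lem:commute} with $r=3$ gives commuting polynomials $Z_i$ of order $x^5c^5$. Now take $\Lambda$ and $V$ from the same lemma for the order $c^5$ and $r=2$, and let $H$ be a Hadamard matrix of order $c^5$. Put
\[
Y_i=(I_{x^5}\otimes\Lambda)(Z_i\otimes I_{c^5}\otimes V)(I_{x^5}\otimes\Lambda)^T,\qquad M=\Lambda(I_{c^5}\otimes H\otimes V)\Lambda^T.
\]
Thus $M=\phi_2(H)$, and $Y_i$ arises by applying $\phi_1$ to each $c^5\times c^5$ block of $Z_i$. This gives the sign conditions, and the formulas give the other assertions.
\end{proof}

\subsection{Short Selectors of a Common Size}
\begin{lemma}\label{lem:short}
If $4\mid g$ and $g\ge4y^{12}$, then $8x^4\in\Ss(g)$ for all $1\le x\le y$.
\end{lemma}
\begin{proof}
Since $2\in\Ss(2)\subseteq\Ss(g)$, we may assume that $x$ is odd. Put $d=x^4$. Proposition \ref{prop:mx} and Lemma \ref{lem:basic} give $8d\in\Ss(4d)$.

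Let $d$ have $e$ ones in its binary expansion, so that $4^e\le4d^2$. Apply Lemma \ref{lem:jw} to the $2e$ Golay polynomials of $[0,2d)$. Then $S$ has order $4^e$ and $SS^*=8dI$. Its exponents fill $[-2d,2d)$, and each row of each coefficient has one nonzero entry in an even column and one in an odd column. Multiplying the odd columns of $z^{4d}S(z^2)$ by $z$ gives a selector, so $8d\in\Ss(4^e)$. The sizes $4d$ and $4^e$ have greatest common divisor $4$ and least common multiple at most $4d^3$. Lemma \ref{lem:basic}(c) finishes the proof.
\end{proof}

\subsection{Codes of Arbitrary Even Length}
\begin{proof}[Proof of Theorem \ref{thm:codes}]
We first prove the following assertion by induction on $j\ge1$.

\smallskip\noindent
$A(j)$: \emph{There is a power $c\ge16$ of $16$, depending only on $j$, such that for all large $N$ there is a size $g=cp^{4\beta}$, with $\log g=O(\sqrt{L_j(N)})$, for which $\Cs(g)$ contains all multiples of $c$ in $[0,N]$.}

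\smallskip
\emph{Step 1: the case $j=1$.} Put $k=\lceil\sqrt{\log N}\rceil$ and $y=2^k$. Let $g=16p^{4\beta}$ be least with $g\ge4y^{12}$. Given $n\le N$, write $n=8^{k-1}n'+n''$ with $0\le n''<8^{k-1}$. By Proposition \ref{prop:ds},
\[
8n=\sum 8^kx^4+\sum 8x'^4,
\]
with at most $s$ terms in each sum, where $x'\le y$, and $x\le y^{k/4}$ has no prime factor above $y$. By \eqref{eq:factors}, each $x$ is a product of exactly $k$ factors in $[1,y]$, after adding ones. Lemmas \ref{lem:short} and \ref{lem:basic} put every term in $\Ss(g)\subseteq\Cs(g)$. Hence $16n\in\Cs(g^{6s})$ by Corollary \ref{cor:sum}, which proves $A(1)$.

\emph{Step 2: multiples of a high power of $g$.} Assume $A(j)$, and apply it to $y=(\log N)^{2\gamma}$ in place of $N$. The resulting $g$ satisfies
\begin{equation}\label{eq:gsmall}
\log g=O\big(\sqrt{L_{j+1}(N)}\big),\qquad \log g=O\big(\sqrt{\log y}\big).
\end{equation}
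In particular $\sqrt y\ge g^{100}$ for large $N$. For $d\le\sqrt y$ we have $gd\in\Cs(g)$, and so $g^2d\in\Ss(g)$. We claim that
\begin{equation}\label{eq:high}
v\ge5,\quad g^v\mid n,\quad 0\le n\le\min(g^{8v},N)\quad\Longrightarrow\quad n\in\Cs(g^{3s}).
\end{equation}
Let $k=\lfloor(v-1)/2\rfloor$ and write $n=2g^{2k}n'$. The integer $n'$ is a sum of at most $s$ positive integers $x\le g^{8v}$ with no prime factor above $\sqrt y$. By \eqref{eq:factors}, each $x$ is a product of at most $1+0.16v\le k$ factors in $[1,\sqrt y]$. Thus $g^{2k}x\in\Ss(g)\subseteq\Cs(g)$, and Corollary \ref{cor:sum} gives \eqref{eq:high}.

\emph{Step 3: prescribing residues.} Put $E=18s$, $G=g^E$ and $v_i=5\cdot2^i$. Suppose $\ell\ge1$, $g^{v_\ell}\le N$ and $u\equiv1\pmod{g^5}$. We construct an integer $\Pi$ with
\begin{equation}\label{eq:hensel}
\Pi\equiv u\pmod{g^{v_\ell}},\qquad 1\le\Pi\le g^{2v_\ell},\qquad G^{2\ell}\Pi\in\Cs(G).
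\end{equation}
Start from $\Pi_0=1$. Given $\Pi_i\equiv u\pmod{g^{v_i}}$, choose $a_i\in[0,g^{v_{i+1}})$ such that $\Pi_{i+1}=\Pi_i(1+a_i)$ is congruent to $u$ modulo $g^{v_{i+1}}$. Then $g^{v_i}\mid a_i$, so $a_i\in\Cs(g^{3s})$ by \eqref{eq:high}. Corollary \ref{cor:sum} gives $2(1+a_i)\in\Cs(G)$. Since also $G/2\in\Ss(G)$, Lemma \ref{lem:basic} gives $G^2(1+a_i)\in\Ss(G)$. Multiplying these $\ell$ lengths does not increase the size, so $\Pi=\Pi_\ell$ satisfies \eqref{eq:hensel}.

\emph{Step 4: general lengths.} Let $B$ be a large constant and let $g^B\le n\le N$. Choose $\ell$ with $g^{4v_\ell}\le n<g^{8v_\ell}$. As $B$ is large, $\ell\ge1$ and $2E\ell+5\le v_\ell$. Let $n_0$ be the least nonnegative residue of $n-G^{2\ell}$ modulo $G^{2\ell}g^5$, and apply Step 3 to $u=(n-n_0)/G^{2\ell}$. The number $n-n_0-G^{2\ell}\Pi$ is nonnegative and divisible by $g^{v_\ell}$, so \eqref{eq:high} applies to it. Therefore $n$ is the sum of two members of $\Cs(G)$ and of $n_0$, where
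\[
n_0\equiv n\pmod g,\qquad n_0<g^{2E\ell+5},\qquad \ell\le\log\log_gn.
\]
Perform this reduction twice, stopping earlier if the remainder is below $g^B$. The final remainder is at most $g^{O(\log\log y)}$, which is at most $y$ by \eqref{eq:gsmall}. If $c\mid n$, this remainder is a multiple of $c$ and lies in $\Cs(g)\subseteq\Cs(G)$. Thus every multiple $n\le N$ of $c$ is a sum of five members of $\Cs(G)$, and $2n\in\Cs(G^{15})$. This proves $A(j+1)$ with the constant $c^{15E}$.

Finally, take $g$ from $A(j)$, and let $n\le N$ be even. Then $n/2$ is the sum of a multiple of $c$ and of fewer than $c$ ones, so $n\in\Cs(g^{3c})$. The exponent of $p$ in this size is $o(L_j(N))$. Multiplying the size by a Hadamard order $16p^{4\beta'}$ gives the theorem, with $16c^{3c}$ in place of $c$.
\end{proof}

\section{Construction of Hadamard Matrices from Codes}
The codes of Theorem \ref{thm:codes} give only Hadamard orders divisible by $p^{4\beta}$. We now remove this restriction.

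\begin{theorem}\label{thm:main}
For every $j\ge1$ there are constants $t$ and $C$ such that, for every positive integer $m$, there is a Hadamard matrix of order $2^tm$ of the form
\[
\begin{bmatrix}T&*\\ *&*\end{bmatrix},
\]
where $T$ is a square block-Toeplitz matrix with block size at most $CL_j(m)$, and the border has at most $CL_j(m)$ rows and columns.
\end{theorem}

\begin{theorem}\label{thm:circ}
For every $j\ge1$ there are constants $t$ and $C$ such that, for all $m\le x$ with $o(x)$ exceptions, there is a block-circulant Hadamard matrix of order $2^tm$ with block size at most $CL_j(m)$.
\end{theorem}

Table \ref{tab} compares the parameters with those of \cite{dujiang}. In Section \ref{sec:par} we choose three coprime code sizes. In Section \ref{sec:two} we build two weighing matrices from circulants, and in Section \ref{sec:part} we partition an all-one matrix into copies of their patterns. Sections \ref{sec:toep} and \ref{sec:circ} complete the two proofs.

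\begin{table}[t]
\caption{Hadamard matrices of order $2^tm$ with shift structure}\label{tab}
\centering
\begin{tabular}{|c|c|c|c|c|}
\hline
Construction&Range&Exponent $t$&Block size&Structure\\ \hline
\cite{dujiang}&all odd $m$&$6\lfloor\frac1{40}\log m\rfloor+10$&$\Theta(m^{3/20})$&block-circulant\\ \hline
Theorem \ref{thm:main}&all $m$&constant&$O(L_j(m))$&block-Toeplitz, border $O(L_j(m))$\\ \hline
Theorem \ref{thm:circ}&almost all $m$&constant&$O(L_j(m))$&block-circulant\\ \hline
\end{tabular}
\end{table}

\subsection{Choice of Parameters}\label{sec:par}
Let $m$ be large and $w=64m$. Take $c$ from Theorem \ref{thm:codes} for the index $j+5$, and put
\[
\beta=\lceil L_{j+5}(w)\rceil,\qquad g=c\,3^{4\beta},\qquad\kappa=c^{15},
\]
\[
b=3^{20\beta},\qquad a=5^{20\varphi(2g)},\qquad a'=7^{20\beta},\qquad\Delta=aba',
\]
where $\varphi$ is Euler's function. Then $a\equiv1\pmod{2g}$ and $\varphi(2g)\ge\beta$. Theorem \ref{thm:codes} and Corollary \ref{cor:blocks} provide commuting codes of any three even lengths up to $w$, in each of the sizes $a\kappa$, $b\kappa$ and $a'\kappa$. Moreover $\log\Delta=O(g)=o(L_{j+3}(m))$, so $\Delta\le L_{j+2}(m)$.

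Call a number \emph{sparse} if it equals $64(4096^i+k)$ with $1\le i\le\Delta$ and $0\le k<315$. An interval of sparse length has at most $18$ Golay polynomials. A sparse number is at most $L_{j+1}(m)^{O(1)}$, which is $o(L_j(m))$.

\begin{lemma}\label{lem:sparse}
Every residue class modulo $\Delta$ contains a sparse number.
\end{lemma}
\begin{proof}
The residues congruent to $1$ modulo $315$ form the product of a cyclic $3$-group, a cyclic $5$-group and a cyclic $7$-group. Since $4095=3^2\cdot5\cdot7\cdot13$, the number $4096$ generates each factor and hence the product. So $4096^i+k$ takes all values modulo $\Delta$, and $64$ is invertible.
\end{proof}

Choose a sparse $h$ such that $\rho=2h$ satisfies $\rho\equiv-w\pmod{ab}$ and $\rho\equiv w\pmod{a'}$. Then
\[
w+\rho=abu,\qquad w-\rho=a'u',
\]
where $u$ and $u'$ are multiples of $64$. For $\ell\ge2\rho$, let $B_\ell$ be the circulant $\{0,1\}$-matrix of order $\ell$ whose $(x,y)$ entry is $1$ when $y-x\bmod\ell$ lies in $[0,\rho)$. Put
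\[
W=I_{ab}\otimes B_u,\qquad W'=I_{a'}\otimes B_{u'}.
\]
We refer to the index sets of their diagonal blocks as \emph{cycles}.

\subsection{Two Weighing Matrices with Circulant Blocks}\label{sec:two}
The patterns
\[
P_-=J-W,\qquad P_+=\begin{bmatrix}W'&J\\J&W'^T\end{bmatrix}
\]
have orders $w+\rho$ and $2(w-\rho)$, and all their row and column sums equal $w$.

\begin{proposition}\label{prop:two}
Let $\lambda=2^{65}\kappa$. There are weighing matrices of weight $\lambda w$ with patterns $P_+\otimes J_\lambda$ and $P_-\otimes J_\lambda$. In each of them, for fixed row and column indices of $J_\lambda$, the submatrix between any two cycles is circulant.
\end{proposition}
\begin{proof}
Rotating the columns within a cycle preserves circulants. We may therefore replace all bands, including the transposed ones, by the band with offsets $[-h,h)$.

For $P_+$, take a code $Y$ of size $a'\kappa$ and length $u'/2$, together with $M$ from Corollary \ref{cor:blocks}. Consider $Y\otimes P$ and the matrices $f\,(I_{a'}\otimes M)\otimes I_2$, where $f$ runs over the Golay polynomials of $[0,h)$. They form a commuting family with $\nu=\kappa(a'u'/2+h)=\kappa w/2$. Pad the family with zeros to $r=65$, apply Lemma \ref{lem:jw}, and replace $z$ in $\widetilde S$ by the cyclic shift of order $u'$. This gives the first matrix.

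For $P_-$ we construct two commuting families of order $ab\kappa$. Divide $[0,u/2)$ into consecutive intervals of lengths
\[
h,\ x_1,\ x_2,\ y_0,\ y_1,\ y_2,\ y_3,
\]
where $x_1,x_2$ are sparse and the $y_i$ are even; they will be chosen below. We name each interval by its length. At each exponent, the coefficients in the two families will have disjoint supports, with the following patterns. The first factor has order $a$, the second has order $b$, and a factor $J_\kappa$ is omitted.
\begin{equation}\label{eq:table}
\begin{array}{c|c|c}
\text{interval}&\text{first family}&\text{second family}\\ \hline
h&I\otimes(J-I)&(J-I)\otimes J\\
x_1&I\otimes(J-I)&(J-I)\otimes J+I\otimes I\\
x_2&I\otimes J&(J-I)\otimes J\\
y_0&0&J\otimes J\\
y_1,y_2,y_3&J\otimes J&0
\end{array}
\end{equation}

\emph{The first family.} Take $Y_1,Y_2,Y_3,M$ from Corollary \ref{cor:blocks}, where $Y_i$ has size $a\kappa$ and is shifted to occupy the interval $y_i$. Let $Q$ be the Paley matrix of order $b$. The family consists of
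\begin{itemize}
\item $f\,(I_a\otimes M)\otimes Q$, for the Golay polynomials $f$ of the intervals $h$ and $x_1$;
\item $f\,(I_a\otimes M)\otimes J_b$, for those of the interval $x_2$;
\item $Y_1\otimes Q$, $Y_1\otimes I_b$, $Y_2\otimes(J_b-I_b)$, $Y_2\otimes I_b$ and $Y_3\otimes J_b$.
\end{itemize}
It is a commuting family with at most $59$ members. Put $e=h+x_1$. By \eqref{eq:golay}, its sum $\sum TT^*$ is the Kronecker product of $\kappa I_{a\kappa}$ with
\[
e(bI-J)+x_2bJ+ay_1\big((b+1)I-J\big)+ay_2\big(2I+(b-2)J\big)+ay_3bJ.
\]
Thus $\sum TT^*=\frac14\kappa wI$, provided that
\begin{align}
a\big((b+1)y_1+2y_2\big)&=w/4-be,\label{eq:I}\\
aby_3&=e-bx_2+a\big(y_1-(b-2)y_2\big).\label{eq:J}
\end{align}

To solve these equations, use Lemma \ref{lem:sparse} to choose $x_1$ and then $x_2$ with
\[
be\equiv w/4\pmod a,\qquad e\equiv-w/4\pmod b,\qquad bx_2\equiv e\pmod a.
\]
Then $q=(w/4-be)/a$ is a positive multiple of $16$. Let $y_1$ be the largest multiple of $4$ with $(b+1)y_1\le q$. Equation \eqref{eq:I} defines an even $y_2$ with $0\le y_2<2(b+1)$. The right side of \eqref{eq:J} is even and divisible by $a$. Modulo $b$ it equals $e+a(y_1+2y_2)\equiv e+w/4\equiv0$, by \eqref{eq:I}. So \eqref{eq:J} defines an even integer $y_3$. Up to errors $O(\log^2m)$,
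\[
y_1=\frac{w}{4a(b+1)},\qquad y_3=\frac{y_1}b,\qquad y_1+y_3=\frac u4.
\]
Hence $y_3>0$, and the remaining length $y_0$ is positive and even.

\emph{The second family.} Since $(a-1)/g$ is even, Theorem \ref{thm:codes} and Lemma \ref{lem:basic}(b) give a selector $X$ of size $g$ and length $a-1$. Take codes $U,U'$ of size $g$ and lengths $h+x_1+x_2+y_0$ and $y_0$. Apply Corollary \ref{cor:blocks} to
\[
\xi X(\xi)U(z),\qquad z^{h+x_1+x_2}U'(z),\qquad 0,
\]
where $\xi$ is a second variable. This gives two polynomials of order $b\kappa$ and a Hadamard matrix $M'$. Add the matrices $f\,(I_b\otimes M')$, where $f$ runs over the Golay polynomials of the interval $x_1$. Now replace $\xi$ by the cyclic shift of order $a$, acting on a new tensor factor. The powers $\xi,\dots,\xi^{a-1}$ sum to $J_a-I_a$. After reordering the tensor factors, we obtain a commuting family with the patterns in the last column of \eqref{eq:table}.

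By construction $\sum TT^*$ is a constant multiple of $I$ for this family. The multiple is the number of nonzero coefficients in a row, counted over all members. By \eqref{eq:table}, the two families together have $\kappa(abu/2-h)=\kappa w/2$ such coefficients per row. The first has $\kappa w/4$, so the second also has $\nu=\kappa w/4$.

Apply Lemma \ref{lem:jw} with $r=64$ to each family, and replace $z$ by the cyclic shift of order $u$. The terms $z^{-1}T^*$ place at the exponent $-1-i$ the transpose of the pattern at $i$. We obtain two weighing matrices $W_1,W_2$ of weight $\lambda w/4$ with disjoint supports, whose patterns add up to $P_-\otimes J_{\lambda/2}$. The required matrix is
\[
W_1\otimes\begin{bmatrix}1&1\\1&1\end{bmatrix}+W_2\otimes\begin{bmatrix}1&-1\\-1&1\end{bmatrix}.\qedhere
\]
\end{proof}

\subsection{Partition of the All-One Matrix}\label{sec:part}
We want the bands of $P_+$ to fill the holes of $P_-$, although they run along cycles of different lengths. The next lemma shows that this difference disappears when two copies are taken together.

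For a partition $\Pp$ of $[0,n)$ into intervals, let $W_\Pp$ be the block-diagonal matrix with a block $B_\ell$ for each interval of length $\ell$.

\begin{lemma}\label{lem:trade}
Suppose that all intervals in the common refinement of $\Pp$ and $\Qp$ have length at least $2\rho$. Call their first $\rho$ and last $\rho$ points \emph{end points}. There is a permutation matrix $\Theta$, moving only end points, such that
\[
\begin{bmatrix}W_\Pp\\W_\Pp\Theta\end{bmatrix}\quad\text{and}\quad\begin{bmatrix}W_\Qp\\W_\Qp\Theta\end{bmatrix}
\]
differ by a permutation of the rows indexed by end points.
\end{lemma}
\begin{proof}
Number the intervals of the refinement. Let interval $i$ be followed cyclically by interval $\pi(i)$ in its part of $\Pp$, and by interval $\sigma(i)$ in its part of $\Qp$. Call a row a \emph{joining row} if its index is among the last $\rho-1$ points of an interval. All other rows are the same in $W_\Pp$ and $W_\Qp$. The joining rows of $W_\Pp$ are supported on the last $k$ points of interval $i$ and the first $\rho-k$ points of interval $\pi(i)$, for all $i$ and $1\le k<\rho$. Denote this collection of supports by $\mathcal J(\pi)$. For $W_\Qp$ the collection is $\mathcal J(\sigma)$.

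Every permutation is conjugate to its inverse, so there is a $\tau$ with $\tau\pi^{-1}\sigma\tau^{-1}=\sigma^{-1}\pi$. Put $\mu=\sigma\tau\pi^{-1}$. Then
\[
\mu\pi\tau^{-1}=\sigma,\qquad\mu\sigma\tau^{-1}=\pi.
\]
Let right multiplication by $\Theta$ move the last $\rho$ columns of interval $i$ to the last $\rho$ columns of interval $\tau(i)$, and its first $\rho$ columns to the first $\rho$ columns of interval $\mu(i)$, preserving their order. This interchanges $\mathcal J(\pi)$ and $\mathcal J(\sigma)$. Hence, in both stacked matrices, the joining rows consist of one copy of $\mathcal J(\pi)$ and one of $\mathcal J(\sigma)$. The other rows agree.
\end{proof}

By a \emph{copy} of a pattern we mean a matrix obtained from it by permuting rows, permuting columns, and inserting zero rows and columns. Call an index in $[0,4w)$ \emph{exceptional} if it lies within $4\rho$ of a multiple of $w/\Delta$. The remaining indices form $4\Delta$ \emph{long intervals}, each of length at least $w/\Delta-10\rho$.

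\begin{proposition}\label{prop:partition}
The matrix $J_{4w}$ is a sum of eight copies of $P_-$ or $P_-^T$ and four copies of $P_+$. Every row and every column meets exactly four copies. The rows in a long interval all meet the same four copies, and correspond in each of them to consecutive rows of one cycle, in the same order. The same holds for columns.
\end{proposition}
\begin{proof}
Divide $[0,2w)$ into three intervals of lengths $w-\rho$, $2\rho$, $w-\rho$, and put $B=B_{2\rho}$. Then $J_{2w}=E_1+E_2+E_3$, where
\[
E_1=\begin{bmatrix}J-W'&J&0\\J&J-B&0\\0&0&0\end{bmatrix},\quad
E_2=\begin{bmatrix}0&0&0\\0&B&J\\0&J&J-W'^T\end{bmatrix},\quad
E_3=\begin{bmatrix}W'&0&J\\0&0&0\\J&0&W'^T\end{bmatrix}.
\]
Each row and each column meets two of these matrices, and $E_3$ is a copy of $P_+$.

Let $\Pp$ divide $[0,w+\rho)$ into $ab$ intervals of length $u$. Let $\Qp$ divide it into $a'$ intervals of length $u'$ followed by one of length $2\rho$. Then $P_-=J-W_\Pp$, and the nonzero part of $E_1$ is $J-W_\Qp$. The matrices $B$ and $(J-B)^T$ differ by a rotation of columns. So the nonzero part of $E_2$ is $(J-W_\Qp)^T$, after this rotation and after listing the third interval before the second.

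The cut points $iu$ and $ku'$ lie within $\rho$ of $iw/(ab)$ and $kw/a'$, respectively. As $\gcd(ab,a')=1$, distinct cut points are at least $w/\Delta-2\rho$ apart, except for $w-\rho$ and $w+\rho$. Hence Lemma \ref{lem:trade} applies. Extend its $\Theta$ by the identity to order $2w$. Let $\Theta'$ act as $\Theta^T$ on the nonz```
```latex
ero rows of $E_2$, in the order just described, and fix the other rows.

Regard $J_{4w}$ as a $2\times2$ array of blocks, and decompose the block $(i,k)$, for $i,k\in\{0,1\}$, as
\[
J_{2w}=\Theta'^kE_1\Theta^i+\Theta'^kE_2\Theta^i+\Theta'^kE_3\Theta^i.
\]
For fixed $k$, the two pieces coming from $E_1$ occupy the same columns, and their rows are those of $J-W_\Qp$ and $(J-W_\Qp)\Theta$. By Lemma \ref{lem:trade}, these rows can be regrouped into $J-W_\Pp$ and $(J-W_\Pp)\Theta$, which are two copies of $P_-$. In the same way, for fixed $i$, the columns of the two pieces coming from $E_2$ can be regrouped into two copies of $P_-^T$. Regrouping does not change the number of pieces that meet a row or a column, so this number is four.

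Finally, all ends of cycles are exceptional. So are all indices affected by $\Theta$, by $\Theta'$, by the rotation or by the regrouping, since they lie within $3\rho$ of multiples of $w/\Delta$. This gives the assertion on long intervals.
\end{proof}

\begin{remark}
The decomposition $E_1+E_2+E_3$ is modelled on Miyamoto's construction \cite{miyamoto}, where the holes have width one and $P_-$ is the pattern of a conference matrix. A wider band lets us prescribe divisors of $w+\rho$ and of $w-\rho$ independently, and Lemma \ref{lem:trade} reconciles the resulting cycle lengths.
\end{remark}

\subsection{Block-Toeplitz Hadamard Matrices}\label{sec:toep}
We now combine the twelve pieces in the manner of Craigen's weaving \cite{weaving}.

\begin{proof}[Proof of Theorem \ref{thm:main}]
Let $m$ be large. On the $k$th copy in Proposition \ref{prop:partition}, place the corresponding weighing matrix from Proposition \ref{prop:two}, or its transpose. Write $A_k(x,y)$ for its $\lambda\times\lambda$ block at position $(x,y)$, which is zero outside the copy.

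For each row $x$, assign the four columns of a Hadamard matrix of order $4$ to the four copies that meet $x$, and call them $r_{x,k}$. Define vectors $s_{y,k}$ for each column $y$ in the same way. Make both assignments constant on long intervals. Let $H$ have the blocks
\begin{equation}\label{eq:H}
H(x,y)=\sum_kA_k(x,y)\otimes r_{x,k}s_{y,k}^T,
\end{equation}
where $k$ runs over the copies that meet both $x$ and $y$. Exactly one term is nonzero, so $H$ is a sign matrix of order $16\lambda w$. Since $s_{y,k}^Ts_{y,l}=4\delta_{kl}$,
\[
\sum_yH(x,y)H(x',y)^T=4\sum_k\Big(\sum_yA_k(x,y)A_k(x',y)^T\Big)\otimes r_{x,k}r_{x',k}^T.
\]
This vanishes for $x\ne x'$. For $x=x'$ it equals $4\lambda wI\otimes\sum_kr_{x,k}r_{x,k}^T=16\lambda wI$. Thus $H$ is a Hadamard matrix of order $2^{10}\lambda m$, where $\lambda$ is a power of two depending only on $j$.

Keep the first $\ell=\lfloor w/\Delta\rfloor-10\rho$ indices of each long interval, and move all other indices to the border. The border has $O(\Delta\rho)=o(L_j(m))$ rows and columns. Fix a long interval of rows, a long interval of columns, and a position within the $4\lambda\times4\lambda$ blocks. By Propositions \ref{prop:two} and \ref{prop:partition}, each term of \eqref{eq:H} then gives an $\ell\times\ell$ Toeplitz matrix, and so does their sum. Order the retained indices first by their position within the long interval. The retained part is then block-Toeplitz with block size $16\lambda\Delta=o(L_j(m))$.

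Each of the finitely many remaining $m$ has a Hadamard matrix of order $2^tm$ for all large $t$ \cite{seberry}, which we regard as a single block. The Kronecker product with a Hadamard matrix of order $2$ doubles the order, the block size and the border. So we may enlarge $t$ and $C$ to cover all $m$.
\end{proof}

\begin{corollary}
There is an absolute constant $t$ such that, for every multiple $N$ of $2^t$, some Hadamard matrix of order $N$ can be applied to a vector in $O(N\log N)$ complex arithmetic operations, using precomputed constants.
\end{corollary}
\begin{proof}
Take $j=1$ in Theorem \ref{thm:main}. The border costs $O(N\log N)$ operations. The rest is a $K\times K$ array of Toeplitz matrices of a common order $\ell$, with $K=O(\log N)$ and $K\ell\le N$. Embed them in circulants whose order is a power of two less than $4\ell$. The $K$ forward and $K$ inverse FFTs cost $O(N\log N)$ operations, and the products in the frequency domain cost $O(K^2\ell)=O(N\log N)$.
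\end{proof}

\subsection{Block-Circulant Hadamard Matrices}\label{sec:circ}
Theorem \ref{thm:main} supplies many new Hadamard orders to Lemma \ref{lem:basic}. With them we can remove the border when $m$ has three small divisors.

\begin{proposition}\label{prop:div}
For every $j\ge1$ there are constants $t_1,t_2$ with the following property. Let $m$ be large and divisible by $d_1d_2d$, where $d_1,d_2\ge L_j(m)$ are coprime and $d\ge(d_1d_2)^2$. Then there is a code of size $2^{t_1}d$ and length $2^{t_2}m/d$.
\end{proposition}
\begin{proof}
Apply Theorem \ref{thm:codes} with the index $j+2$, with $N=m^2$ and with $\beta=\lceil L_{j+2}(N)\rceil$. Put $g_p=cp^{4\beta}$ for $p=3,5,7,11$, and note that $1155^{4\beta}\le L_j(m)$ for large $m$. By Theorem \ref{thm:main} there is a constant power of two $D\ge c$ all of whose multiples are Hadamard orders.

Fix $i\in\{1,2\}$, and put $h=Dd_i$ and $n=2c^2m/(dd_i)\le N$. Since $m/(dd_i)\ge1155^{4\beta}$, we can write $n=n'+n''$, where $n'$ and $n''$ are nonnegative multiples of $2g_3g_5$ and $2g_7g_{11}$, respectively. Lemma \ref{lem:basic} gives
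\[
n'\in\Ss(g_3)\cap\Ss(g_5)\subseteq\Ss(h)\subseteq\Cs(h),
\]
and similarly $n''\in\Cs(h)$. Let $U'$ and $U''$ be corresponding codes.

Apply Lemma \ref{lem:jw} to $U'\otimes I_h$ and $z^{n'}I_h\otimes U''$. Then $S$ has order $4h^2$, its exponents fill $[-n,n)$, and $SS^*=4hnI$. Give the column $(x,y,\epsilon)\in(\Z/h\Z)^2\times\{0,1\}^2$ the colour consisting of $x+y$ and the parity of $\epsilon$. Each row of each coefficient of $S$ has exactly one nonzero entry of each colour. Number the colours $0,\dots,2h-1$, and multiply the columns of colour $k$ in $z^{2hn}S(z^{2h})$ by $z^k$. This produces a selector, so
\[
8c^2Dm/d=4hn\in\Ss(4D^2d_i^2).
\]
The length on the left does not depend on $i$. By Lemma \ref{lem:basic}(c) and (d), it belongs to $\Ss(4D^2d)\subseteq\Cs(4D^2d)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:circ}]
Consider the three intervals $(L_{k+1}(x),L_k(x)]$ with $k=j+4$, $j+3$, $j+1$. The product of the primes in any one of them is $x^{o(1)}$. Hence the proportion of $m\le x$ with no prime factor in that interval is $\prod_p(1-1/p)+o(1)$, and this tends to zero by Mertens' theorem.

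So all but $o(x)$ integers $m\in(\sqrt x,x]$ have prime factors $d_1,d_2,d$ in the three intervals, respectively. These satisfy the hypotheses of Proposition \ref{prop:div} with the index $j+5$. The resulting code gives a block-circulant Hadamard matrix of order $2^{t_1+t_2}m$, with block size $2^{t_1}d=O(L_j(m))$.
\end{proof}

\section{Conclusions}
We have replaced the logarithmic exponent of \cite{dujiang} by a constant, and the polynomial block size by any fixed iterated logarithm. The matrices are block-circulant for almost all $m$, and block-Toeplitz with an equally small border for every $m$.

Two stronger statements remain out of reach. The first is $t=2$: our exponent depends on $j$ and is very large. The second is the removal of the border for all $m$. When $m$ is a large prime, a block size that divides $2^tm$ and is smaller than $m$ must divide $2^t$. Removing the border would therefore give binary periodic complementary sets of bounded cardinality at a bounded multiple of every prime length. Our construction does not provide these, because the odd part of the size in Theorem \ref{thm:codes} is unbounded.

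\end{document}
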